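\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Corol}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Bc}{\mathcal B}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Singular integrals with rough radial and angular factors]
{Weak type $(1,1)$ of singular integrals\\ with rough radial and angular factors\\ and endpoint bounds on Morrey spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular integrals of R.~Fefferman, with kernel $\Omega(y/|y|)h(|y|)|y|^{-n}$ on $\rn$, $n\ge2$, are of weak type $(1,1)$ when $\Omega\in L\log L$ has integral zero and $h$ is merely bounded. The same is true for their maximal truncations, and for $h$ uniformly in some $L_\gamma$, $\gamma>1$, on dyadic intervals. This supplies the endpoint of the $L_p$ theorem of Duoandikoetxea and Rubio de Francia and extends Seeger's theorem to kernels which are regular in no direction. When both factors are bounded we also obtain sparse domination, the weak type $(1,1)$ for all $A_1$ weights and the Coifman--Fefferman inequality for all $A_\infty$ weights, together with their versions on weighted Morrey spaces. Everything follows from a power decay estimate for a maximal oscillation operator, which is proved by removing the angular factor with van der Corput's inequality.
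\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

A basic class of operators outside the Calder\'on--Zygmund theory is formed by the rough singular integrals
\begin{equation}\label{i1}
T_{\Omega,h}f(x)=\text{p.v.}\int_{\rn}\frac{\Omega(y/|y|)\,h(|y|)}{|y|^n}f(x-y)\,dy,\qquad n\ge2,
\end{equation}
where $\Omega$ has integral zero on the unit sphere. For $h\equiv1$ and $\Omega\in L\log L$ they are bounded on $L_p$, $1<p<\infty$, by the theorem of Calder\'on and Zygmund \cite{CZ56}. R.~Fefferman \cite{Fe79} discovered in 1979 that, for Lipschitz $\Omega$, an arbitrary bounded function $h$ can be inserted in the kernel without losing the $L_p$ bounds. Duoandikoetxea and Rubio de Francia \cite{DuRu86} showed that both factors may be rough at the same time: $h\in L_\infty$ and $\Omega\in L_q$, $q>1$, suffice for $1<p<\infty$, and for bounded $\Omega$ all $A_p$ weights are admissible. For the extension to $\Omega\in L\log L$ and beyond see \cite{FP97,AP02}.

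The endpoint $p=1$ is more delicate. For $h\equiv1$, after the work of Christ \cite{Ch88}, Christ and Rubio de Francia \cite{CR88} and Hofmann \cite{Ho88}, the weak type $(1,1)$ was proved by Seeger \cite{Se96} for $\Omega\in L\log L$ in every dimension. The corresponding result for the maximal truncations is a recent theorem of Lai \cite{Lai25}. Weighted and sparse versions are in \cite{Va96,CCDO17,LPRR19} and, for the maximal truncations, in \cite{Wu26}. Additional factors in the kernel have been allowed when they are regular, for instance by Fan and Sato \cite{FS04} and by Ding and Lai \cite{DL19}. In all these arguments the kernel has some regularity along the rays from the origin. When $\Omega$ is smooth one can use instead the regularity along spheres. The kernel of \eqref{i1} has neither, and as far as we know its weak type $(1,1)$ has remained open even for $n=2$ and $\Omega,h\in L_\infty$. It cannot be deduced from the size and Fourier decay conditions on which the $L_p$ theory rests (see Subsection \ref{ss:ex}).

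We solve this problem. If $T^*$ is the maximal truncation of \eqref{i1}, we prove that
\begin{equation}\label{i2}
|\{x\in\rn:T^*f(x)>t\}|\le\frac Ct\int_{\rn}|f|
\end{equation}
for all $\Omega\in L\log L$ with integral zero and all $h\in L_\infty$ (Theorem \ref{T1} and Corollary \ref{CFef}). Unbounded functions $h$ in the usual classes $\Delta_\gamma$, $\gamma>1$, are also allowed. The cancellation of $\Omega$ is only used to know that the truncated operators are uniformly bounded on $L_2$. The theorems of Seeger and Lai are the case $h\equiv1$, and we do not use them.

One motivation comes from Morrey spaces. Duoandikoetxea and Rosenthal \cite{DR18} transferred Muckenhoupt weighted inequalities to weighted Morrey spaces, including weak-type inequalities at $p=1$ and inequalities with $A_\infty$ weights. For $T_{\Omega,h}$ their applications are confined to $p>1$, because the Lebesgue space estimates required by these two parts of their method were not available. We prove them in Theorem \ref{T2}: for bounded $\Omega$ and $h$, inequality \eqref{i2} holds with any $A_1$ weight, and $T^*$ is controlled by the Hardy--Littlewood maximal operator in $L_{p,w}$ for all $0<p<\infty$ and $w\in A_\infty$. The Morrey estimates follow.

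The main step is an estimate for the dyadic pieces $K_j$ of the kernel. It says that, simultaneously for all $j$, the function $K_j*g$ is almost constant at scale $2^j\delta$:
\begin{equation}\label{i3}
\Big\|\sup_{j\in\Z}\ \sup_{|z|\le2^j\delta}|K_j*g(\cdot+z)-K_j*g|\Big\|_6\le C\delta^c\|g\|_6 .
\end{equation}
We expand the kernel in radial frequencies and spherical harmonics. Where one of the two frequencies is much larger than the other, we use a version of Seeger's microlocal decomposition. The new case is that of comparable frequencies, and there different translates of the kernel can be strongly correlated. For instance, $|y_2|^{i\tau}=|y|^{i\tau}|y_2/|y||^{i\tau}$ is a radial function times an angular one, and it is invariant under horizontal translations. In this case we apply van der Corput's inequality along rays. It eliminates $\Omega$ and leaves a majorant with small mean, which is built from kernels with a smooth angular factor. The previous case then shows that the majorant is almost constant at scale $\delta$. The combination of a Cauchy--Schwarz step with a simpler smoothing estimate was suggested by work on multilinear oscillatory inequalities such as \cite{Ch20}. In passing from \eqref{i3} to the operators we use the Rademacher--Menshov argument of Krause and Lacey \cite{KL20} and the usual stopping time construction of sparse families.

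Section \ref{sec2} contains the notation and some elementary facts. The oscillation estimate is proved in Section \ref{sec3}. In Section \ref{sec4} we deduce the weak-type and weighted inequalities for general kernels of product form, and Section \ref{sec5} is devoted to the applications.

\section{Notation, Morrey spaces and preliminaries}\label{sec2}

Throughout the paper $n\ge2$. The unit sphere is $\Sp$, with surface measure $d\theta$ and operators $\nabla_\Sp$, $\dv_\Sp$, $\Delta_\Sp$. We write $\|\cdot\|_p$ for the norm of $L_p$, $L_{p,w}$ for the Lebesgue space with weight $w$, and $\hat g(\xi)=\int g(x)e^{-ix\cdot\xi}dx$. For a cube $Q$ with side $\ell(Q)$ we put $\av{f}_Q=|Q|^{-1}\int_Qf$. The Hardy--Littlewood maximal operator is $M$, and $M_pf=(M|f|^p)^{1/p}$. The notation $X\lesssim Y$ means $X\le CY$. The letter $c$ stands for a small positive exponent. Both $C$ and $c$ may change from line to line.

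We use the Muckenhoupt classes $A_p$ and the reverse H\"older classes $RH_\sigma$, with the convention $RH_1=A_\infty$. Recall that every $w\in RH_\sigma$, $\sigma\ge1$, belongs to $RH_{\sigma+\epsilon}$ for some $\epsilon>0$ and to some $A_p$. A family $\mathcal S$ of dyadic cubes is \emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\mathcal S$, with $|E_Q|\ge|Q|/2$.

\begin{Def}
For $0<p<\infty$ and $-n/p\le\alpha<0$, the Morrey spaces $L_p^\alpha(w)$ and $L_p^\alpha(dx,w)$ are given by the quasinorms
\[
\sup_Qw(Q)^{-\frac1p-\frac\alpha n}\|f\chi_Q\|_{L_{p,w}}\qquad\text{and}\qquad\sup_Q|Q|^{-\frac1p-\frac\alpha n}\|f\chi_Q\|_{L_{p,w}} .
\]
If $X$ is one of them, its weak version $WX$ has the quasinorm $\sup_{t>0}t\|\chi_{\{|f|>t\}}\|_X$.
\end{Def}

\begin{Rem}\label{Rext}
We will need the following case of \cite[Theorem 4.1]{DR18}. Suppose that a family of pairs $(F,G)$ of nonnegative functions satisfies $\int Gw\le C\int Fw$ for all $w\in A_1$, with $C$ depending only on $[w]_{A_1}$. Let $1\le p<\infty$, $w\in A_p$ and $-n/p\le\alpha<0$. Then $\|G\|_X\lesssim\|F\|_X$ for $X=L_p^\alpha(w)$, and also for $X=L_p^\alpha(dx,w)$ if $w\in RH_\sigma$, $\sigma>1$, and $\alpha\le-n/(p\sigma)$.
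\end{Rem}

\begin{Def}
A function $h$ on $(0,\infty)$ is in $\Delta_\gamma$, $1<\gamma\le\infty$, if $\|h\|_{\Delta_\gamma}=\sup_{j\in\Z}\|h(2^j\cdot)\|_{L_\gamma(1,2)}$ is finite. A \emph{product kernel} is a function
\[
K(y)=\Omega(y/|y|)\,h(|y|)\,|y|^{-n},\qquad\Omega\in L\log L(\Sp),\quad h\in\Delta_\gamma\ \text{for some }\gamma>1 .
\]
We set $K_j=K\chi_{\{2^j<|y|\le2^{j+1}\}}$, $T_{\epsilon,R}f=(K\chi_{\{\epsilon<|y|\le R\}})*f$, and
\[
T^*f=\sup_{0<\epsilon<R<\infty}|T_{\epsilon,R}f|,\qquad M_Kf=\sup_{j\in\Z}|K_j|*|f| .
\]
\end{Def}

No cancellation is included in this definition. When it is needed, we assume that
\begin{equation}\label{L2}
\sup_{0<\epsilon<R<\infty}\|T_{\epsilon,R}\|_{L_2\to L_2}<\infty .
\end{equation}
For $t\ge1$, let $K^{[t]}$ be the kernel formed with $\Omega\chi_{\{|\Omega|\le t\}}$ and $h\chi_{\{|h|\le t\}}$. We have $\sup_j\|K_j\|_1<\infty$ and
\begin{equation}\label{tail}
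e(t):=\sup_j\|K_j-K_j^{[t]}\|_1\lesssim\int_{|\Omega|>t}|\Omega|+t^{1-\gamma},\qquad\text{so that}\quad\sum_{s\ge0}e(2^{\epsilon s})<\infty
\end{equation}
for every $\epsilon>0$ (here we take $\gamma<\infty$, as we may).

\begin{Def}
Let $\osc_\delta F(x)=\sup_{z\in[-\delta,\delta]^n}|F(x+z)-F(x)|$. For $u\in L_2(\R\times\Sp)$ supported in $[1/2,3]\times\Sp$ and $j\in\Z$ we define
\[
A_j^ug(x)=\iint g(x+2^jr\theta)\,u(r,\theta)\,dr\,d\theta .
\]
For a sequence $(u_j)$ of such functions and a given $\delta\in(0,1]$, we denote by $[u_j]_p$ the norm on $L_p(\rn)$ of the sublinear operator
\[
g\mapsto\sup_{j\in\Z}\osc_{2^j\delta}(A_j^{u_j}g).
\]
It is a seminorm on sequences. We also write $\|u\|_*=\|u\|_2+\|\partial_ru\|_2+\|\nabla_\Sp u\|_2$, with derivatives taken on $\R\times\Sp$.
\end{Def}

\begin{Lem}
For $z\in[-2^j,2^j]^n$ and $v\in\rn$,
\begin{align}
|A_j^ug(x+z)|&\lesssim\|u\|_2\,M_2g(x),\label{e:a}\\
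|A_j^ug(x+z+2^jv)-A_j^ug(x+z)|&\lesssim|v|(1+|v|)^{n/2}\|u\|_*\,M_2g(x).\label{e:b}
\end{align}
Consequently, for $2<p\le\infty$,
\begin{equation}\label{e:c}
[u_j]_p\lesssim\sup_j\|u_j\|_2\qquad\text{and}\qquad[u_j]_p\lesssim\delta\sup_j\|u_j\|_* .
\end{equation}
\end{Lem}

\begin{proof}
We have $A_j^ug(x)=\int g(x+2^jy)\tilde u(y)\,dy$ with $\tilde u(r\theta)=r^{1-n}u(r,\theta)$. The function $\tilde u(\cdot-v)-\tilde u$ is supported in $B(0,3+|v|)$ and its $L_2$ norm is $\lesssim|v|\,\|u\|_*$. Apply the Cauchy--Schwarz inequality.
\end{proof}

We fix $\omega\in C_c^\infty(1/2,3)$ with $0\le\omega\le1$ and $\omega=1$ on $[1,2]$, and we identify $\T=\R/2\pi\Z$ with $[0,2\pi)$. Each $U\in L_2(\T\times\Sp)$ has an orthogonal expansion
\[
U(r,\theta)=\sum_{k\in\Z}\sum_{l\ge0}e^{ikr}U_{k,l}(\theta),\qquad-\Delta_\Sp U_{k,l}=l(l+n-2)U_{k,l}.
\]
The \emph{spectrum} of $U$ is the set of pairs $(k,l)$ with $U_{k,l}\ne0$. The function $\omega(r)U(r,\theta)$, extended by zero to $\R\times\Sp$, is denoted by $\omega U$, and $b\otimes a$ stands for $b(r)a(\theta)$.

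\section{Oscillation estimates for averages with product kernels}\label{sec3}

In this section the constants depend only on $n$ and on the Lebesgue exponents. We start with kernels which oscillate much faster in one variable than in the other. For $0<\kappa\le1$ let
\[
\Gamma_\kappa=\big\{(k,l):\ \max(|k|,l)\ge\kappa^{-2},\ \ \min(|k|,l)\le\kappa\max(|k|,l)\big\}.
\]

\begin{Prop}\label{P1}
Let $\delta\le\kappa\le1$ and $2<p<\infty$. If the spectra of all the $U_j$ lie in $\Gamma_\kappa$, then $[\omega U_j]_p\lesssim\kappa^{1/(2p)}\sup_j\|U_j\|_2$.
\end{Prop}

\begin{proof}
Let $\sup_j\|U_j\|_2=1$. After splitting each $U_j$ in two, we can assume that all the spectra lie in one of the regions
\[
\text{(I)}\quad l\ge\kappa^{-2},\ |k|\le\kappa l;\qquad\qquad\text{(II)}\quad|k|\ge\kappa^{-2},\ l\le\kappa|k| .
\]
We will show that the operator
\[
\mathcal Mg(x)=\sup_j\sup_{z\in[-2^j\kappa,2^j\kappa]^n}|A_j^{\omega U_j}g(x+z)|
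\]
is of weak type $(2,2)$ with norm $\lesssim(\kappa\log(2/\kappa))^{1/2}\lesssim\kappa^{1/4}$. Since it is bounded on $L_\infty$, the result follows by interpolation. By approximation, we may suppose that only finitely many $U_j$ are nonzero, that their spectra are finite, and that $\hat g\in C_c^\infty(\rn\setminus\{0\})$.

(a) \emph{Decomposition of $g$.} Let $\mathcal V$ be a maximal $\kappa$-separated subset of $\Sp$. Take a smooth partition of unity $\{\zeta_\nu\}_{\nu\in\mathcal V}$, with $\zeta_\nu\ge0$ supported in $C_\nu=\{\theta:|\theta-\nu|\le2\kappa\}$ and $|\nabla_\Sp\zeta_\nu|\lesssim1/\kappa$. Let $\pi_\nu$ be the orthogonal projection onto $\R\nu$ in case (I), and onto $\nu^\perp$ in case (II). The letter $e$ will run over an orthonormal basis of its range, with $e=\nu$ in case (I). Define
\[
\hat g_\nu=\frac{\kappa^2|\xi|^2}{\kappa^2|\xi|^2+|\pi_\nu\xi|^2}\,\hat g,\qquad\hat\Phi_{\nu,e}=\frac{-i\,e\cdot\xi}{\kappa^2|\xi|^2+|\pi_\nu\xi|^2}\,\hat g,
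\]
and $G_\nu=(|g_\nu|^2+\kappa^2\sum_e|\nabla\Phi_{\nu,e}|^2)^{1/2}$. Then
\begin{equation}\label{dec}
g=g_\nu+\sum_ee\cdot\nabla\Phi_{\nu,e},\qquad\|G_\nu\|_2^2=\frac1{(2\pi)^n}\int\frac{\kappa^2|\xi|^2}{\kappa^2|\xi|^2+|\pi_\nu\xi|^2}|\hat g|^2d\xi .
\end{equation}
For $\xi\neq0$ and $\kappa\le t\le1$, the points $\nu$ with $|\pi_\nu\xi|\le t|\xi|$ lie in a band of width $O(t)$ or in two caps of radius $O(t)$. As $n\ge2$, there are $O(t\kappa^{1-n})$ of them in both cases. Summing over dyadic values of $t$ we get
\begin{equation}\label{count}
\sum_\nu\|G_\nu\|_2^2\lesssim\kappa^{2-n}\|g\|_2^2 .
\end{equation}

(b) \emph{A pointwise bound.} We claim that for each $j$ there is $W_j\ge0$ with $\|W_j\|_2\lesssim1$ such that, for all $x$,
\begin{equation}\label{pt}
|A_j^{\omega U_j}g(x)|\lesssim\sum_\nu\int_{1/2}^3\int_{C_\nu}G_\nu(x+2^jr\theta)\,W_j(r,\theta)\,d\theta\,dr .
\end{equation}
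The functions $g_\nu$ and $\nabla\Phi_{\nu,e}$ are obtained from $g$ by multipliers homogeneous of degree zero. So we can take $j=0$ and $x=0$, and we drop the index $j$. For $\Phi=\Phi_{\nu,e}$ put $\phi(r,\theta)=\Phi(r\theta)$. Then $\partial_r\phi=\theta\cdot\nabla\Phi$, and $\nabla_\Sp\phi$ is $r$ times the tangential part of $\nabla\Phi$. For a smooth tangent field $Z(r,\theta)$ with compact support in $r$, two integrations by parts give
\begin{equation}\label{ibp}
\iint\partial_r\phi\ \dv_\Sp Z=\iint\nabla_\Sp\phi\cdot\partial_rZ .
\end{equation}

In case (I) let $Y=\omega\nabla_\Sp\Delta_\Sp^{-1}U$, so that $\|Y\|_2\lesssim\kappa^2$ and $\|\partial_rY\|_2\lesssim\kappa$. We have $\omega U=\sum_\nu u_\nu$ with $u_\nu=\dv_\Sp(\zeta_\nu Y)$, and $|u_\nu|\lesssim|U|+|Y|/\kappa$. By \eqref{dec} and \eqref{ibp},
\[
\iint g\,u_\nu=\iint g_\nu u_\nu+\iint(\nu-\theta)\cdot\nabla\Phi\ u_\nu+\iint\nabla_\Sp\phi\cdot\zeta_\nu\partial_rY .
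\]
Since $|\nu-\theta|\le2\kappa$ on $C_\nu$, we get \eqref{pt} with $W=|U|+|Y|/\kappa+|\partial_rY|/\kappa$.

In case (II) let $V=\partial_r^{-1}U$, so that $\|V\|_2\le\kappa^2$ and $\|\nabla_\Sp V\|_2\lesssim\kappa$. Now put $u_\nu=\zeta_\nu\omega U$. With $e_T=e-(e\cdot\theta)\theta$ we have
\[
e\cdot\nabla\Phi=(e\cdot\theta)\,\partial_r\phi+r^{-1}e_T\cdot\nabla_\Sp\phi .
\]
On $C_\nu$ the first term is $O(G_\nu)$, because $|e\cdot\theta|\le2\kappa$. For the second one let $Z=r^{-1}\omega V\zeta_\nu e_T$. Then $r^{-1}u_\nu e_T=\partial_rZ-(\omega/r)'V\zeta_\nu e_T$, and \eqref{ibp} gives
\[
\iint r^{-1}u_\nu\,e_T\cdot\nabla_\Sp\phi=\iint\partial_r\phi\ \dv_\Sp Z-\iint(\omega/r)'V\zeta_\nu\,e_T\cdot\nabla_\Sp\phi .
\]
As $|\dv_\Sp Z|\lesssim|\nabla_\Sp V|+|V|/\kappa$, we get \eqref{pt} with $W=|U|+|\nabla_\Sp V|/\kappa+|V|/\kappa^2$.

(c) \emph{The maximal estimate.} The points $z+r\theta$ with $z\in[-\kappa,\kappa]^n$, $1/2\le r\le3$ and $\theta\in C_\nu$ lie in a tube $\Theta_\nu$ centered at the origin, with axis $\nu$, length $C$ and radius $C\kappa$. Let $M^\nu F(x)$ be the supremum of the averages of $|F|$ over $x+2^j\Theta_\nu$, $j\in\Z$. A linear change of variables shows that $M^\nu$ is of weak type $(1,1)$ uniformly in $\nu$ and $\kappa$. The caps $C_\nu$ have bounded overlap, so \eqref{pt} and the Cauchy--Schwarz inequality give
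\[
(\mathcal Mg)^2\lesssim\sum_\nu H_\nu,\qquad H_\nu=\kappa^{n-1}M^\nu(G_\nu^2).
\]
By \eqref{count}, $|\{H_\nu>t\}|\le c_\nu/t$ with $\sum_\nu c_\nu\lesssim\kappa\|g\|_2^2$. We add these estimates as in \cite{SW69}. Let $N=\#\mathcal V\lesssim\kappa^{1-n}$. If $\sum H_\nu>t$, then either some $H_\nu$ exceeds $t$, or $\sum H_\nu\chi_{\{t/(2N)<H_\nu\le t\}}>t/2$. The last sum has integral at most $(1+\log2N)\sum c_\nu$. Hence $|\{\sum H_\nu>t\}|\lesssim t^{-1}\kappa\log(2/\kappa)\|g\|_2^2$, as required.
\end{proof}

\begin{Corol}\label{C1}
For any $U_j\in L_2(\T\times\Sp)$,
\[
[\omega U_j]_3\lesssim\delta^{1/18}\sup_j\big(\|U_j\|_2+\|\nabla_\Sp U_j\|_2\big).
\]
\end{Corol}

\begin{proof}
Let $\kappa=\delta^{1/3}$ and split the spectrum into three parts. By \eqref{e:c}, the part with $\max(|k|,l)<\kappa^{-2}$ contributes $\delta\kappa^{-2}=\kappa$. By Proposition \ref{P1}, the part in $\Gamma_\kappa$ contributes $\kappa^{1/6}$. In the remaining part $l>1/\kappa$. Its $L_2$ norm is then at most $\kappa\|\nabla_\Sp U_j\|_2$, and \eqref{e:c} applies again.
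\end{proof}

The next proposition is the key to the paper. It deals with one scale and one frequency annulus, but both factors of the kernel are arbitrary and the constant does not depend on the annulus.

\begin{Prop}\label{P2}
There is $c_0=c_0(n)\in(0,1/3]$ with the following property. Let $a\in L_2(\Sp)$, $b\in L_4(\T)$ and $u=\omega(b\otimes a)$. If $f\in L_6$ and $\hat f$ is supported in $\{\lambda/2\le|\xi|\le2\lambda\}$ for some $\lambda>0$, then
\[
\|\osc_\delta A_0^uf\|_6\lesssim\delta^{c_0}\|a\|_2\|b\|_4\|f\|_6 .
\]
\end{Prop}

\begin{proof}
Let the three norms on the right be $1$. Write $f=\varphi_\lambda*f$, where $\varphi_\lambda=\lambda^n\varphi(\lambda\cdot)$ and $\hat\varphi$ is a fixed smooth function supported in $\{1/4\le|\xi|\le4\}$. For $d>0$ let $f_d^*(y)=\sup_{|v|\le d}|\nabla f(y+v)|$. Young's inequality gives
\begin{equation}\label{peetre}
\|f_d^*\|_6\le\Big\|\sup_{|v|\le d}|\nabla\varphi_\lambda(\cdot+v)|\Big\|_1\lesssim\lambda(1+\lambda d)^n .
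\end{equation}
If $\lambda\le\delta^{-1/2}$, this implies $\|\osc_\delta f\|_6\lesssim\delta^{1/2}$, and we conclude by Minkowski's inequality. Assume from now on that $\lambda>\delta^{-1/2}$, and set
\[
\kappa=\delta^{1/(18(n+1)^2)},\qquad d=\frac1{\kappa\lambda}\le1,\qquad B=\omega b .
\]

(a) \emph{Removing the angular factor.} For $r\in\R$ define
\[
\mathcal Tf(x,r,\theta)=\frac1d\int_0^df(x+(r+\tau)\theta)B(r+\tau)\,d\tau,\qquad H(x)=\iint|\mathcal Tf(x,r,\theta)|^2dr\,d\theta .
\]
We have $A_0^uf(x)=\iint a(\theta)\,\mathcal Tf(x,r,\theta)\,dr\,d\theta$, and $\mathcal Tf$ vanishes for $r\notin[-1/2,3]$. Thus $|A_0^uf|^2\le4H$, and
\begin{equation}\label{maj}
\osc_\delta A_0^uf\le4\,(H+\osc_\delta H)^{1/2}.
\end{equation}
Expanding the square and translating $r$ we find
\begin{equation}\label{Hexp}
H(x)=\int\Lambda(\tau)\iint f(x+(r+\tau)\theta)\,\overline{f(x+r\theta)}\,B_\tau(r)\,dr\,d\theta\,d\tau,
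\end{equation}
where $\Lambda(\tau)=d^{-1}(1-|\tau|/d)_+$ has integral $1$, and $B_\tau(r)=B(r+\tau)\overline{B(r)}$ satisfies $\|B_\tau\|_2\le1$.

(b) \emph{The size of $H$.} Consider the linear map $g\mapsto\mathcal T(\varphi_\lambda*g)$, with values in $L_2(dr\,d\theta)$. It is bounded on $L_\infty$. For $g\in L_2$ we integrate \eqref{Hexp} in $x$, with $\varphi_\lambda*g$ in place of $f$, and use Plancherel's theorem and $|\int_\Sp e^{i\theta\cdot\xi}d\theta|\lesssim|\xi|^{-1/2}$. The result is at most
\[
C\int\Lambda(\tau)\,|\tau\lambda|^{-1/2}d\tau\ \|g\|_2^2\lesssim(d\lambda)^{-1/2}\|g\|_2^2=\kappa^{1/2}\|g\|_2^2 .
\]
So the map has norm $\lesssim\kappa^{1/4}$ on $L_2$, and $\lesssim\kappa^{1/12}$ on $L_6$ by interpolation. Therefore
\begin{equation}\label{Hsize}
\|H\|_3\lesssim\kappa^{1/6}.
\end{equation}

(c) \emph{The oscillation of $H$.} Take a partition of unity $\{\zeta_\nu\}$ on $\Sp$ as in Proposition \ref{P1}, but at scale $\rho=\kappa^{n+2}$. It has $O(\rho^{1-n})$ elements. Let
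\[
F_{\tau,\nu}(y)=f(y+\tau\nu)\overline{f(y)},\qquad u_{\tau,\nu}=B_\tau\otimes\zeta_\nu .
\]
For $|\tau|\le d$ and $\theta$ in the support of $\zeta_\nu$ we have $|f(y+\tau\theta)-f(y+\tau\nu)|\le2\rho d\,f_d^*(y)$. Using this in \eqref{Hexp} with $y=x+r\theta$, we obtain
\[
H=\int\Lambda(\tau)\sum_\nu A_0^{u_{\tau,\nu}}F_{\tau,\nu}\,d\tau+E,\qquad|E|\le2\rho d\int\Lambda(\tau)\,A_0^{|B_\tau|\otimes1}(|f|f_d^*)\,d\tau .
\]
By \eqref{e:a} and \eqref{peetre},
\[
\|\osc_\delta E\|_3\lesssim\rho d\,\|M_2(|f|f_d^*)\|_3\lesssim\rho d\lambda\kappa^{-n}=\kappa .
\]
In the main term $\|F_{\tau,\nu}\|_3\le1$. Moreover $u_{\tau,\nu}=\omega U$, where $U=B(r+\tau)\overline{b(r)}\zeta_\nu(\theta)$ satisfies $\|U\|_2+\|\nabla_\Sp U\|_2\lesssim1/\rho$. So Corollary \ref{C1} applies to each summand and gives
\[
\|\osc_\delta H\|_3\lesssim\rho^{-n}\delta^{1/18}+\kappa=2\kappa .
\]
Together with \eqref{maj} and \eqref{Hsize}, this yields $\|\osc_\delta A_0^uf\|_6\lesssim\kappa^{1/12}$.
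\end{proof}

We now sum over scales and frequencies. Here it matters that the angular factor is the same at all scales.

\begin{Thm}\label{Tosc}
There is $c=c(n)>0$ such that, for all $a\in L_2(\Sp)$, all $b_j\in L_4(\R)$ supported in $[1,2]$ and all $0<\delta\le1$,
\[
[b_j\otimes a]_6\lesssim\delta^c\,\|a\|_2\sup_j\|b_j\|_4 .
\]
\end{Thm}

\begin{proof}
Let $\|a\|_2=\sup_j\|b_j\|_4=1$. By \eqref{e:c} we may assume that $\kappa=\delta^{1/3}\le1/2$. We regard $b_j=\omega b_j$ as a function on $\T$. Let $I_0=[0,\kappa^{-1})$ and $I_m=[\kappa^{-m},\kappa^{-m-1})$ for $m\ge1$. Denote by $a_m$ the part of $a$ with degrees $l\in I_m$, and by $b_{j,m}$ the part of $b_j$ with frequencies $|k|\in\bigcup_{|m'-m|\le1}I_{m'}$. Then $\sum_m\|b_{j,m}\|_2^2\lesssim1$, and $\|b_{j,m}\|_4\lesssim1$ by the theorem of M.~Riesz.

The function $b_j\otimes a-\sum_mb_{j,m}\otimes a_m$ is an orthogonal projection of $b_j\otimes a$ and has spectrum in $\Gamma_\kappa$. By Proposition \ref{P1} it contributes $O(\kappa^{1/12})$. Next let $\eta=\delta^{c_0/3}$. By orthogonality, the sum of the terms $b_{j,m}\otimes a_m$ with $\|a_m\|_2\le\eta$ has $L_2$ norm $O(\eta)$, and by \eqref{e:c} it contributes $O(\eta)$. There remain at most $\eta^{-2}$ values of $m$, which do not depend on $j$. Hence it is enough to prove, for each fixed $m$, that
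\begin{equation}\label{band}
[u_j]_6\lesssim\delta^{c_0}\log(1/\delta),\qquad u_j=\omega(b_{j,m}\otimes a_m).
\end{equation}

We have $\|u_j\|_*\lesssim\kappa^{-m-2}$. For $m=0$, \eqref{e:c} gives $[u_j]_6\lesssim\delta\kappa^{-2}=\kappa\le\delta^{c_0}$. Let $m\ge1$. Then $u_j=\dv_\Sp Y_j$ with $Y_j=\omega b_{j,m}\nabla_\Sp\Delta_\Sp^{-1}a_m$, and $\|Y_j\|_2\lesssim\kappa^m$. Take a smooth $\hat\psi$ equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $S_i$ be the operator with multiplier $\hat\psi(2^{-i}\xi)$, and $P_i=S_i-S_{i-1}$. Choose integers $i_0<i_1$ with $2^{i_0}\approx\kappa^{1-m}$ and $2^{i_1}\approx\kappa^{-m-3}$, $i_1\geq0$. At scale $j$ we write
\[
g=S_{i_0-j}g+(g-S_{i_1-j}g)+\sum_{i_0<i\le i_1}P_{i-j}g .
\]
Let $z\in[-2^j,2^j]^n$. For the first term we integrate by parts on $\Sp$, and use $|\nabla S_ig|\lesssim2^iMg$ and \eqref{e:a}:
\[
|A_j^{u_j}S_{i_0-j}g(x+z)|\lesssim2^{i_0}A_j^{|Y_j|}(Mg)(x+z)\lesssim\kappa\,M_2(Mg)(x).
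\]
For the second term, \eqref{e:b} gives
\begin{align*}
|A_j^{u_j}(g-S_{i_1-j}g)(x+z)|&\le\int|\psi(v)|\,|A_j^{u_j}g(x+z)-A_j^{u_j}g(x+z-2^{j-i_1}v)|\,dv\\
&\lesssim2^{-i_1}\|u_j\|_*\,M_2g(x)\lesssim\kappa\,M_2g(x).
\end{align*}
Both bounds are uniform in $j$, so these two terms contribute $O(\kappa)$. There are $O(\log(1/\delta))$ values of $i$ in the third term. For each of them, Proposition \ref{P2} and a dilation give
\[
\Big\|\sup_j\osc_{2^j\delta}(A_j^{u_j}P_{i-j}g)\Big\|_6^6\lesssim\delta^{6c_0}\sum_j\|P_{i-j}g\|_6^6\lesssim\delta^{6c_0}\|g\|_6^6 .
\]
The last inequality follows by interpolation between $L_2(\ell_2)$ and $L_\infty(\ell_\infty)$. This proves \eqref{band}.
\end{proof}

For a product kernel $K$ and an integer $s\ge0$ we write
\[
\Oc_s^Kg=\sup_{j\in\Z}\osc_{2^{j-s}}(K_j*g).
\]

\begin{Corol}\label{C2}
Let $1<q\le\infty$ and $q'<p<\infty$. There is $c=c(n,p,q)>0$ such that
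\[
\|\Oc_s^Kg\|_p\lesssim2^{-cs}\|\Omega\|_q\|h\|_{\Delta_q}\|g\|_p .
\]
\end{Corol}

\begin{proof}
Let $\|\Omega\|_q=\|h\|_{\Delta_q}=1$, and suppose first that $q=\infty$. We have $K_j*g=A_j^{b_j\otimes a}g$ with $a(\theta)=\Omega(-\theta)$ and $b_j(r)=r^{-1}h(2^jr)\chi_{(1,2]}(r)$. So the case $p=6$ is Theorem \ref{Tosc}. Since $\Oc_s^Kg\lesssim Mg$, the other values of $p$ follow by interpolation.

If $q<\infty$, choose $q_1\in(p',q)$ and let $t=2^{\epsilon s}$. The kernel $K^{[t]}$ contributes $O(t^22^{-cs})$ by the first case. The function $2^{jn}(K_j-K_j^{[t]})(2^j\cdot)$ has $L_{q_1}$ norm $O(t^{1-q/q_1})$. By H\"older's inequality, the contribution of $K-K^{[t]}$ is then pointwise $O(t^{1-q/q_1}M_{q_1'}g)$, and $q_1'<p$. Take $\epsilon$ small.
\end{proof}

\section{Weak-type and weighted inequalities: general results}\label{sec4}

In this section the constants may also depend on the norms of $\Omega$ and $h$ in the spaces under consideration, and on the supremum in \eqref{L2} when this condition is assumed. None of these quantities increases if $h$ is replaced by $h\chi_{(2^{-N},2^N]}$. By monotone convergence we can therefore assume in the proofs that \emph{$h$ vanishes outside $(2^{-N},2^N]$}, provided the estimates do not depend on $N$.

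We first treat the bad part of a Calder\'on--Zygmund decomposition.

\begin{Prop}\label{Pbad}
Let $K$ be a product kernel. Let $\{Q\}$ be disjoint dyadic cubes with $\mu=\sum|Q|<\infty$, and let $\beta_Q$ be supported in $Q$, with $\int\beta_Q=0$ and $\|\beta_Q\|_1\le|Q|$. Define
\[
\Bc(x)=\sup_{\epsilon<R}\Big|\sum_Q\int_{\max(\epsilon,\ell(Q))<|y|\le R}K(y)\beta_Q(x-y)\,dy\Big| .
\]
There is a constant $C_0$ such that $|\{\Bc>C_0\}|\lesssim\mu$. If moreover $\Omega\in L_q$ and $h\in\Delta_q$, $1<q\le\infty$, then $\|(\Bc-C_0)_+\|_p\lesssim\mu^{1/p}$ for $1<p<q$.
\end{Prop}

\begin{proof}
Write $\ell(Q)=2^{j_Q}$ and, for $s\ge0$,
\[
\Bc_s(K,\beta)=\sup_{l\in\Z}\Big|\sum_{Q:\,j_Q+s\ge l}K_{j_Q+s}*\beta_Q\Big| .
\]
For each $s$ only finitely many cubes contribute, since $\mu<\infty$ and $K_j=0$ for $|j|>N$.

(a) \emph{Reduction to $\Bc_s$.} Moving $\epsilon$ and $R$ to powers of $2$ changes the sum in the definition of $\Bc$ by at most $2\sup_j|K_j|*\sum_{j_Q\le j}|\beta_Q|$. The functions $\beta_Q^+=\frac12(|\beta_Q|-\av{|\beta_Q|}_Q\chi_Q)$ satisfy the same hypotheses as the $\beta_Q$, and $\sum\av{|\beta_Q|}_Q\chi_Q\le1$. Hence
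\begin{equation}\label{red}
\Bc\le2\sup_j\|K_j\|_1+2\sum_{s\ge0}\Bc_s(K,\beta)+8\sum_{s\ge0}\Bc_s(|K|,\beta^+).
\end{equation}
Note that $|K|$ is also a product kernel.

(b) \emph{The estimate of $\Bc_s$.} We show that, for $1<p<q\le\infty$,
\begin{equation}\label{Bs}
\|\Bc_s(K,\beta)\|_p\lesssim2^{-cs}\|\Omega\|_q\|h\|_{\Delta_q}\,\mu^{1/p}.
\end{equation}
Normalize the two norms to be $1$, and let $F_Q=K_{j_Q+s}*\beta_Q$ and $\tilde K(y)=K(-y)$. Since $\beta_Q$ has integral zero,
\[
\Big|\int F_Q\,g\Big|=\Big|\int\beta_Q\,(\tilde K_{j_Q+s}*g)\Big|\le|Q|\inf_Q\Oc_s^{\tilde K}g\le\int_Q\Oc_s^{\tilde K}g .
\]
By duality and Corollary \ref{C2}, every subfamily $\mathcal Q$ of cubes satisfies
\begin{equation}\label{sub}
\Big\|\sum_{Q\in\mathcal Q}F_Q\Big\|_p\lesssim2^{-cs}\Big(\sum_{Q\in\mathcal Q}|Q|\Big)^{1/p}.
\end{equation}

It remains to insert the supremum over $l$. The function $F_Q$ is supported in $2^{s+3}Q$. This cube is contained in a cube $J_Q$ of side $2^{s+5}\ell(Q)$ belonging to one of $3^n$ fixed shifted dyadic grids (see \cite{HLP13}). After splitting the family, we may assume that all the $J_Q$ belong to the same grid. Let $\mathcal J$ be the set of these cubes and $D=2^{(s+5)n}$. As the cubes $Q$ are disjoint,
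\begin{equation}\label{carl}
\sum_{J\in\mathcal J,\,J\subset J_0}|J|\le D|J_0|\qquad(J_0\in\mathcal J).
\end{equation}
Define the generation of $J\in\mathcal J$ as the number of cubes of $\mathcal J$ which contain it, and give $Q$ the generation of $J_Q$. The cubes of $\mathcal J$ containing a given point form a chain, so
\[
\Bc_s(K,\beta)\le\sup_m\Big|\sum_{\operatorname{gen}Q\le m}F_Q\Big| .
\]
Let $X_m$ be the union of the cubes of $\mathcal J$ of generation $m$. We have $|X_1|\le D\mu$, and \eqref{carl} implies $|X_{m+2D}|\le|X_m|/2$. Group the generations into the blocks $(2Dk,2D(k+1)]$, $k\ge0$. The cubes $Q$ of the $k$-th block lie in $X_{2Dk+1}$, so their total measure $\mu_k$ is at most $\min(1,2^{-k}D)\mu$.

An initial segment of a block is a disjoint union of dyadic subintervals of the block with different lengths, and there are $1+\log_2(2D)\lesssim s+1$ possible lengths. For each length, we bound the largest of the corresponding sums by the $\ell_p$ norm of all of them and apply \eqref{sub}. Thus the maximal partial sum within the $k$-th block has $L_p$ norm $\lesssim(s+1)2^{-cs}\mu_k^{1/p}$. Since $\sum_k\mu_k^{1/p}\lesssim(s+1)\mu^{1/p}$, we obtain \eqref{Bs} with a smaller $c$.

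(c) \emph{Conclusion.} The second assertion follows from \eqref{red} and \eqref{Bs}. For the first one, let $t=2^{\epsilon s}$ with $\epsilon$ small. By \eqref{Bs} with $p=2$ and $q=\infty$, and by the definition of $e(t)$,
\[
\|\Bc_s(K^{[t]},\beta)\|_2\lesssim2^{(2\epsilon-c)s}\mu^{1/2},\qquad\|\Bc_s(K-K^{[t]},\beta)\|_1\le e(2^{\epsilon s})\,\mu .
\]
Both bounds are summable in $s$ by \eqref{tail}. Chebyshev's inequality gives $|\{\sum_s\Bc_s(K,\beta)>1\}|\lesssim\mu$. The same holds for $|K|$ and $\beta^+$, and we finish with \eqref{red}.
\end{proof}

\begin{Thm}\label{T1}
Let $n\ge2$ and $K(y)=\Omega(y/|y|)h(|y|)|y|^{-n}$, with $\Omega\in L\log L(\Sp)$ and $h\in\Delta_\gamma$ for some $\gamma>1$. Then $M_K$ is of weak type $(1,1)$. If \eqref{L2} holds, then $T^*$ is of weak type $(1,1)$.
\end{Thm}

\begin{proof}
(a) \emph{A Cotlar-type inequality.} Assume \eqref{L2}, and let $Tg=K*g$ and $g\in L_2\cap L_\infty$. We claim that
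\begin{equation}\label{cotlar}
T^*g\lesssim M(Tg)+M_2g+M_Kg+\sum_{s\ge0}\Oc_s^Kg .
\end{equation}
Up to the term $M_Kg$, it is enough to bound $\sum_{j\ge l}K_j*g(x)$ for each $l$. Let $P=x+[-2^l,2^l]^n$. For $x'\in P$, this sum differs from
\[
\sum_{j\ge l}K_j*g(x')=Tg(x')-\sum_{j<l}K_j*(g\chi_{2P})(x')
\]
by at most $\sum_s\Oc_s^Kg(x)$. Average over $x'\in P$ and apply \eqref{L2} to the last term. This proves \eqref{cotlar}.

(b) \emph{The Calder\'on--Zygmund decomposition.} By homogeneity it suffices to estimate the level sets at one fixed large height. We may assume $f\ge0$. Decompose $f=g+2^{n+1}\sum\beta_Q$ at height $1$, so that $\|g\|_\infty\le2^n$, $\|g\|_2^2\lesssim\|f\|_1$, and the $\beta_Q$ are as in Proposition \ref{Pbad} with $\mu\le\|f\|_1$. Outside $\bigcup3Q$ we have $T^*(\sum\beta_Q)\le\Bc$, and the proposition takes care of this term.

For the good part, $M_2g$ and $M_Kg$ are bounded by a constant. With $t=2^{\epsilon s}$,
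\[
\Oc_s^Kg\le\Oc_s^{K^{[t]}}g+2e(2^{\epsilon s})\|g\|_\infty,\qquad\|\Oc_s^{K^{[t]}}g\|_2\lesssim2^{(2\epsilon-c)s}\|g\|_2,
\]
by Corollary \ref{C2}. Thus \eqref{cotlar} and \eqref{tail} give $T^*g\le C+F$ with $\|F\|_2^2\lesssim\|f\|_1$. The weak type of $T^*$ follows.

Finally, outside $\bigcup3Q$ we have $M_Kf\le C+2^{n+1}\Bc$, where $\Bc$ is now formed with the kernel $|K|$. Proposition \ref{Pbad} does not require \eqref{L2}, so the assertion about $M_K$ follows too.
\end{proof}

More integrability of the kernel gives weighted estimates.

\begin{Thm}\label{T2}
Let $1<q\le\infty$, $\Omega\in L_q(\Sp)$ and $h\in\Delta_q$, and assume \eqref{L2}. Let $f$ be locally integrable.
\begin{enumerate}
\item For $q'<p<\infty$, and with the supremum taken over all sparse families,
\[
\int T^*f\,|g|\lesssim\sup_{\mathcal S}\sum_{Q\in\mathcal S}|Q|\,\av{|f|}_Q\,\av{|g|^p}_{3Q}^{1/p}.
\]
\item For $0<p<q$ and $w\in RH_{(q/p)'}$, we have $\|T^*f\|_{L_{p,w}}\lesssim\|Mf\|_{L_{p,w}}$.
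\item For $w\in A_1\cap RH_{q'}$ and $t>0$, we have $t\,w(\{T^*f>t\})\lesssim\int|f|w$.
\end{enumerate}
In particular, for $q=\infty$, \textup{(2)} holds for all $0<p<\infty$ and $w\in A_\infty$, and \textup{(3)} holds for all $w\in A_1$. In this case, if $w\in A_1$, the constants depend on $w$ only through $[w]_{A_1}$.
\end{Thm}

\begin{proof}
Theorem \ref{T1} applies to $T$ and to its adjoint, so $T$ is bounded on $L_m$ for $1<m<\infty$. We also have $M_Kg\lesssim M_{q'}g$. By \eqref{cotlar} and Corollary \ref{C2},
\begin{equation}\label{Lm}
\|T^*g\|_m\lesssim\|g\|_m\qquad\text{for }g\in L_2\cap L_\infty\text{ and }\max(2,q')<m<\infty .
\end{equation}

(a) \emph{A pointwise domination.} We construct a sparse family $\mathcal S$ and functions $\Psi_Q\ge0$ supported in $3Q$ such that
\begin{equation}\label{dom}
T^*f\le\sum_{Q\in\mathcal S}\av{|f|}_Q\Psi_Q,\qquad\|\Psi_Q\|_p\le C_p|Q|^{1/p}\quad(0<p<q).
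\end{equation}
For a dyadic cube $Q$ let $T_Q^*f=\sup_{\epsilon<R\le\ell(Q)}|T_{\epsilon,R}(f\chi_Q)|$, which is supported in $3Q$. Suppose that $\av{|f|}_Q=1$, and let $\{P\}$ be the maximal dyadic subcubes of $Q$ with $\av{|f|}_P>2$. Then $\sum|P|\le|Q|/2$ and
\[
f\chi_Q=g+2^{n+2}\sum_P\beta_P,\qquad2^{n+2}\beta_P=(f-\av f_P)\chi_P,\qquad|g|\le2^{n+1}\chi_Q .
\]
In $T_{\epsilon,R}\beta_P$ we separate the parts $|y|\le\ell(P)$ and $|y|>\ell(P)$ of the kernel. This gives
\[
T_Q^*f\le\Psi_Q+\sum_PT_P^*f,\qquad\Psi_Q=\chi_{3Q}\Big(T^*g+2^{n+2}\Bc+2^{n+1}\sum_PT_P^*\chi_P\Big),
\]
where $\Bc$ is formed with the $\beta_P$. Let $1<p<q$ and $m>\max(p,2,q')$. The first two terms of $\Psi_Q$ have $L_p(3Q)$ norm $\lesssim|Q|^{1/p}$, by \eqref{Lm} and Proposition \ref{Pbad}. For the third one, if $\phi\ge0$ and $\|\phi\|_{p'}=1$, then \eqref{Lm} gives
\[
\sum_P\int\phi\,T_P^*\chi_P\lesssim\sum_P|P|^{1/m}\|\phi\chi_{3P}\|_{m'}\lesssim\int_QM_{m'}\phi\lesssim|Q|^{1/p}.
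\]
The values $p\le1$ follow by H\"older's inequality.

By homogeneity, $T_Q^*f\le\av{|f|}_Q\Psi_Q+\sum_PT_P^*f$ in general. We start from $T^*f\le\sum_{\ell(Q)=2^N}T_Q^*f$ and iterate. The process stops because $T_P^*=0$ for $\ell(P)\le2^{-N}$. The selected cubes form a sparse family with $E_Q=Q\setminus\bigcup P$, and \eqref{dom} holds. Assertion (1) follows by H\"older's inequality.

(b) \emph{Weighted estimates.} Let $0<p<q$ and $w\in RH_{(q/p)'}$. We claim that, for any numbers $c_Q\ge0$,
\begin{equation}\label{wt}
\Big\|\sum_{Q\in\mathcal S}c_Q\Psi_Q\Big\|_{L_{p,w}}\lesssim\Big\|\sum_{Q\in\mathcal S}c_Q\chi_{E_Q}\Big\|_{L_{p,w}}.
\end{equation}
By the openness of the reverse H\"older classes, there are $m>p$ and $\sigma>1$ with $w\in RH_\sigma$ and $m\sigma'<q$. Then \eqref{dom} and the $A_\infty$ property give
\[
\int\Psi_Q^mw\lesssim w(3Q)\lesssim w(E_Q),
\]
and the same is true with $p$ in place of $m$. For $p\le1$, \eqref{wt} follows from $(\sum c_Q\Psi_Q)^p\le\sum c_Q^p\Psi_Q^p$. For $p>1$, let $M^w$ be the maximal operator of the doubling measure $w\,dx$. If $\phi\ge0$, then
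\[
\int\Psi_Q\,\phi\,w\lesssim w(3Q)^{1/m}\Big(\int_{3Q}\phi^{m'}w\Big)^{1/m'}\lesssim\int_{E_Q}(M^w\phi^{m'})^{1/m'}w .
\]
Since $m'<p'$, \eqref{wt} follows by duality. Taking $c_Q=\av{|f|}_Q$ we get (2).

For (3) let $t=1$, and choose $p\in(1,q)$ so close to $1$ that $w\in RH_{(q/p)'}$. The cubes $3Q$ with $\av{|f|}_Q>1$ lie in $\{Mf>3^{-n}\}$, whose $w$-measure is $\lesssim\int|f|w$ because $w\in A_1$. To the remaining cubes we apply Chebyshev's inequality and \eqref{wt}. They contribute at most a constant times
\[
\int\min(Mf,1)^pw=p\int_0^1\tau^{p-1}w(\{Mf>\tau\})\,d\tau\lesssim\int|f|w .
\]
For $q=\infty$ and $w\in A_1$, all the constants of $w$ used in (b) are controlled by $[w]_{A_1}$.
\end{proof}

\begin{Rem}
We have not tried to optimize the dependence of the constants on $p$ or on the weight. For $h\equiv1$, quantitative forms of Theorem \ref{T2} can be found in \cite{CCDO17,LPRR19,Wu26}.
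\end{Rem}

\section{Applications to rough operators and to Morrey spaces}\label{sec5}

\subsection{The singular integrals of R.~Fefferman}

\begin{Corol}\label{CFef}
Let $n\ge2$, let $\Omega\in L\log L(\Sp)$ have integral zero, and let $h\in\Delta_\gamma$ for some $\gamma>1$. For every $f\in L_1(\rn)$ the principal value \eqref{i1} exists almost everywhere, and $T_{\Omega,h}$ and $T^*$ are of weak type $(1,1)$. If $\Omega\in L_q$ and $h\in\Delta_q$ for some $q>1$, the conclusions of Theorem \ref{T2} hold.
\end{Corol}

\begin{proof}
We have to check \eqref{L2}. This is known \cite{FP97,AP02}, and we recall the short argument, which goes back to \cite{DuRu86}. If $2^j|\xi|\le1$, then $|\hat K_j(\xi)|\lesssim2^j|\xi|$ by the cancellation of $\Omega$. If $2^s<2^j|\xi|\le2^{s+1}$ with $s\ge0$, let $t=2^{s/16}$. Applying the Cauchy--Schwarz inequality in $r$, expanding the square and integrating in $r$, we get
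\[
|\widehat{K_j^{[t]}}(\xi)|^2\lesssim t^4\iint|2^j(\theta-\theta')\cdot\xi|^{-1/2}d\theta\,d\theta'\lesssim2^{-s/4}.
\]
Hence $|\hat K_j(\xi)|\lesssim2^{-s/8}+e(2^{s/16})$, and $\sum_j|\hat K_j(\xi)|\lesssim1$ by \eqref{tail}. The same bound holds with $h\chi_{(\epsilon,R]}$ in place of $h$, which gives \eqref{L2}. The principal value exists for $f\in C_c^\infty$, and the weak type of $T^*$ extends its existence to $L_1$.
\end{proof}

The constants depend on $h$ only through its norm. In particular, the operators with kernel $e^{i\phi(|y|)}\Omega(y/|y|)|y|^{-n}$ and their maximal truncations are of weak type $(1,1)$ uniformly over all real measurable phases $\phi$.

\subsection{Weighted Morrey spaces}
For bounded kernels $T^*f$ is defined for every locally integrable $f$, so no extension procedure is needed in the following statement.

\begin{Corol}
Let $\Omega$ and $h$ be bounded, and assume that $\Omega$ has integral zero or, more generally, that \eqref{L2} holds.
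\begin{enumerate}
\item If $w\in A_1$ and $-n\le\alpha<0$, then $\|T^*f\|_{WL_1^\alpha(w)}\lesssim\|f\|_{L_1^\alpha(w)}$.
\item If $w\in A_\infty$, $0<p<\infty$ and $-n/p\le\alpha<0$, then $\|T^*f\|_{L_p^\alpha(w)}\lesssim\|Mf\|_{L_p^\alpha(w)}$.
\end{enumerate}
Both estimates hold for the spaces $L_p^\alpha(dx,w)$, with $p=1$ in \textup{(1)}, if in addition $w\in RH_\sigma$, $\sigma>1$, and $\alpha\le-n/(p\sigma)$.
\end{Corol}

\begin{proof}
For (1), apply Remark \ref{Rext} to the pairs $(|f|,t\chi_{\{T^*f>t\}})$, using Theorem \ref{T2}(3). For (2), choose $m$ with $w\in A_m$. By Theorem \ref{T2}(2), the pairs $((Mf)^{p/m},(T^*f)^{p/m})$ satisfy the hypothesis of Remark \ref{Rext}. Its conclusion on $L_m^{\alpha p/m}(w)$ or $L_m^{\alpha p/m}(dx,w)$ is the desired inequality raised to the power $p/m$.
\end{proof}

\subsection{The role of the product structure}\label{ss:ex}
The $L_p$ theory of \cite{DuRu86} applies to any sum of kernels $k_j$ with
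\begin{equation}\label{gen}
|k_j|\lesssim2^{-jn}\chi_{\{|y|\le2^{j+1}\}},\qquad|\hat k_j(\xi)|\lesssim\min(|2^j\xi|,|2^j\xi|^{-1/5}).
\end{equation}
These conditions give no bound at $p=1$. To see this, let $\phi\ge0$ be even, smooth and supported in $\{1<|y|<2\}$, with integral $1$. Put
\[
k_j(y)=2^{-jn}\phi(2^{-j}y)\,m(y),\qquad m(y)=\sin(\tau\sin2\pi y_1),\qquad1\le j\le N .
\]
Each $k_j$ is odd. Van der Corput's lemma and an integration by parts give $|\hat k_j(\xi)|\le C_N\min(\tau^{-1/3},\tau/|\xi|)$. So \eqref{gen} holds with constants independent of $N$ if $\tau$ is large enough in terms of $N$. Let $\mu$ be the counting measure on $\Z^n\cap B(0,2^{N+2})$. Since $m$ is $\Z^n$-periodic, comparing Riemann sums with $\int\phi$ gives
\[
\sum_{j=1}^Nk_j*\mu(x)=m(x)\,(N+O(1))\qquad(|x|\le2^N).
\]
The mass of $\mu$ is $O(2^{Nn})$, and $|m|\ge1/2$ on a fixed proportion of $B(0,2^N)$. Approximating $\mu$ by integrable functions, we see that the weak $(1,1)$ norm of convolution with $\sum k_j$ is at least a constant times $N$. Thus Theorem \ref{T1} depends on the factorization of the kernel, and not only on \eqref{gen}.

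\end{document}
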